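\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\widetilde O}
\newcommand{\CBM}{\textsf{CBM}}
\newcommand{\nx}{\operatorname{next}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\sm}{\setminus}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Vertex Connectivity in the Semi-Streaming Model:\\
Almost-Optimal Passes via a Vertex-Preserving Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Blikstad, Jiang, Mukhopadhyay and Yingchareonthawornchai [STOC'25] proved that
computing the vertex connectivity of an $n$-vertex graph in $\tO(n)$ space takes
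$\widetilde\Omega(\sqrt n)$ passes over the edge stream. Their algorithm uses
$\tO(n^{1.5})$ space and $n^{0.75+o(1)}$ passes. We close this gap up to a
subpolynomial factor.
\begin{itemize}
\item A minimum vertex cut can be found with high probability in $\tO(n)$ space
and $n^{1/2+o(1)}$ passes, even in directed graphs. The semi-streaming pass
complexity of vertex connectivity is therefore $n^{1/2\pm o(1)}$. To our
knowledge, no semi-streaming algorithm with $o(n)$ passes was known.
\item The gap between global and s-t vertex connectivity is additive. Global
vertex connectivity reduces to $n^{o(1)}$ capacitated bipartite matching
instances on $\tO(n)$ vertices, plus $n^{o(1)}\sqrt{\kappa+1}$ passes, where
$\kappa$ is the connectivity.
\end{itemize}
The main step is a way to partition the vertices into regions, each with one
source, so that some region contains a whole side of a minimum cut and has its
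source on that side.
\end{abstract}

\tableofcontents

\section{Introduction}

The vertex connectivity $\kappa$ of a graph is the least number of vertices one
must delete to disconnect it. It can be computed from s-t vertex connectivity,
or equivalently from bipartite matching, and much of the work on the problem
asks how cheap this reduction can be made. Li, Nanongkai, Panigrahi, Saranurak
and Yingchareonthawornchai \cite{LNPSY21} showed that instances with $\tO(m)$
edges in total suffice.\footnote{The input has $n$ vertices and $m$ edges, and
$\tO(\cdot)$ hides factors polylogarithmic in $n$.} Blikstad, Jiang,
Mukhopadhyay and Yingchareonthawornchai \cite{BJMY25} gave reductions with
$n^{o(1)}$ overhead in the parallel and distributed models.

Streaming behaves differently, because memory is governed by the number of
\emph{vertices} in the instances. The authors of \cite{BJMY25} proved that
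vertex connectivity needs $\Omega(n^{1.5})$ bits of two-party communication,
whereas the s-t problem needs only $\tO(n)$ \cite{BBEMN22}. This gives the
following bound.

\begin{theorem}[\cite{BJMY25}]\label{thm:lb}
A randomized $p$-pass streaming algorithm for vertex connectivity in simple
undirected graphs needs $\Omega(n^{1.5}/p)$ bits of space.
\end{theorem}

Their streaming algorithm solves about $\sqrt n$ matching instances of full
size. It uses $\tO(n^{1.5})$ space and $n^{0.75+o(1)}$ passes. The product of
these is $n^{2.25+o(1)}$, far from the lower bound, and solving the instances
one at a time in $\tO(n)$ space would take more than $n$ passes. This leaves the
following question.

\begin{center}
\emph{How many passes does vertex connectivity need in $\tO(n)$ space?\\
Must the $\sqrt n$ separation be multiplied by the cost of bipartite matching?}
\end{center}

\subsection{Our Results: An Almost-Optimal Algorithm and a Reduction}

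We show that the exponent given by Theorem~\ref{thm:lb} is the right one.

\begin{theorem}\label{thm:main}
There is a randomized streaming algorithm that finds a minimum vertex cut of a
simple directed or undirected graph with high probability, using $\tO(n)$ bits
of space and $n^{1/2+o(1)}$ passes.
\end{theorem}

Each factor $n^{o(1)}$ in our results is $2^{O(\log^{2/3}n\,\log\log n)}$. Our
main technical contribution is a reduction that keeps the number of vertices
near-linear. We write \CBM{} for maximum bipartite matching with polynomially
bounded vertex capacities (Section~\ref{sec:problems}).

\begin{theorem}\label{thm:red}
Directed vertex connectivity can be solved with high probability in $\tO(n)$
space, using $n^{o(1)}\sqrt{\kappa+1}$ passes and $n^{o(1)}$ calls to \CBM. Each
call is on a graph with $\tO(n)$ vertices, and a pass over that graph can be
simulated by one pass over the input.
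\end{theorem}

So the $\sqrt n$ term is added to the cost of matching. By
Theorem~\ref{thm:lb} and its communication version, this term cannot be made
polynomially smaller when $\kappa=\Theta(n)$. To deduce Theorem~\ref{thm:main}
we need a matching algorithm that fits in the same budget.
Appendix~\ref{app} supplies one, an interior point method in the line of Lee and
Sidford \cite{LS14}.

\begin{lemma}\label{lem:cbm}
\CBM{} can be solved with high probability in $\tO(n)$ space and $\tO(\sqrt n)$
passes.
\end{lemma}

\subsection{Our Results: Implications}

\paragraph{Two-party communication.}
The reduction also refines the $\tO(n^{1.5})$ protocol of \cite{BJMY25} in terms
of $\kappa$, and it covers directed graphs.

\begin{corollary}\label{cor:cc}
Directed vertex connectivity has randomized two-party communication complexity
at most $n^{1+o(1)}\sqrt{\kappa+1}$.
\end{corollary}

\paragraph{Previous work.}
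In one pass, $k$-vertex connectivity of undirected graphs takes
$\widetilde\Theta(kn)$ space; see \cite{AS23} and the references there. For
exact bipartite matching, Assadi, Jambulapati, Jin, Sidford and Tian
\cite{AJJST22} use $\tO(n)$ space and $n^{3/4+o(1)}$ passes. Van den Brand, Song
and Weng \cite{BSW26} compute flows in $\tO(\sqrt n)$ passes with
$\tO(n^{1.5})$ space. Ghosh and Janfaza \cite{GJ26} find strongly connected
components in $\tO(n)$ space and $n^{1/2+o(1)}$ passes, which decides whether a
digraph has $\kappa\ge1$.

In the sequential model, directed cuts have been approximated in almost-linear
time by Quanrud \cite{Qua26} and Mosenzon \cite{Mos26}. Fleischmann, Li,
Saranurak and Wang \cite{FLSW26} reduce exact directed \emph{edge} connectivity
to flows of total size $\tO(m)$. See \cite{CMT26} for exact directed vertex
cuts. In dense graphs, directed and undirected vertex connectivity are
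equivalent \cite{FJMY25}.

\section{Technical Overview}

We work with a bipartite graph $(A,B)$ and look for a nonempty $L\subseteq A$
minimizing $f(L)=|N(L)|-|L|$. Vertex connectivity is the case in which each
vertex is joined to its closed out-neighborhood. If we know a source $x\in L$,
one matching finds the optimum. Sampling $n/|L|$ sources hits $L$, but each
source then needs its own matching on all of $A$. We will instead give the
sources \emph{disjoint} regions, such that some source in $L$ has a region
containing $L$.

\paragraph{Cells.}
The vertices of $L$ have nearly the same neighborhood \cite{LNPSY21,BJMY25}.
Common-neighborhood clustering \cite{BJMY25} puts $L$ inside a cluster $U$ that
comes with an approximate common neighborhood $Z$. We delete $Z$, after which
$L$ has a value of at most $\Delta=\tO(|L|)$, and then reduce the right side of
the cluster to near-linear size. This \emph{trimming} is the only step, apart
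from matching, that uses polynomially many passes (Section~\ref{sec:cells}).

\paragraph{Following a matching.}
Suppose a matching assigns almost all of $N(L)$ to vertices of $L$. Then almost
all of any large family of disjoint alternating paths from $L$ stay in $L$. We
merge vertices along a random such path, as in Bor\r{u}vka's algorithm and
Lov\'asz's parallel branching algorithm \cite{Lov85}. This gathers all of $L$
around its source (Section~\ref{sec:fans}). The required matching is obtained
by giving the source a large supply.

\paragraph{Competing sources.}
All sources must share one matching, and the others may take $N(L)$ away from
$x$. We lower the supply of every vertex slightly, as in the approximation
algorithms of \cite{CLNPQS21,Qua26,Mos26}. Then the overloaded set $X$ created
by a random set of sources is small. There are three cases
(Section~\ref{sec:red}).
\begin{enumerate}
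\item \emph{$X$ meets $L$.} We draw the next sources from the smaller set $X$.
\item \emph{$X$ misses $L$, and deleting $N(X)$ removes nearly all the value of
$L$.} The merging then stops with $L$ in many pieces. Individual vertices may
still have very different neighborhoods, but the pieces can reach nearly the
same deleted vertices. Clustering the pieces gives a cell with much smaller
$\Delta$.
\item \emph{Neither happens.} After deleting $N(X)$, a few more sources barely
interfere with $x$. The binary encoding from the isolating cut lemma
\cite{LP20} labels the neighborhood of $x$, and merging puts all of $L$ in the
region of $x$.
\end{enumerate}
The algorithm guesses the case. The first two cases occur only
$O(\log^{2/3}n)$ times, so all guesses are right with probability $n^{-o(1)}$.

\section{Preliminaries}

\subsection{Terminology}

A \emph{vertex cut} of a digraph is a partition $(L,S,R)$ of its vertices with
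$L,R\ne\emptyset$ and no arc from $L$ to $R$. Its size is $|S|$. A complete
graph has $\kappa=n-1$. We treat an undirected edge as two opposite arcs.

Until Section~\ref{sec:main} the input is a simple bipartite graph with $n$
vertices, left side $A$ and right side $B$. For $X\subseteq A$ and
$Z\subseteq B$ put
\[
f(X)=|N(X)|-|X|,\qquad f_Z(X)=|N(X)\sm Z|-|X|,\qquad
\lambda=\min_{X\neq\emptyset}f(X).
\]
We fix an inclusion-minimal nonempty set $L$ with $f(L)=\lambda$. It is used
only in the analysis. We put $h=\lceil\log_2n\rceil$ and assume that $n$ is
large.

\begin{lemma}\label{lem:extreme}
If $\emptyset\ne Y\subseteq L$, then $|N(L)\sm N(Y)|\le|L\sm Y|$, and
$f_Z(Y)\ge f_Z(L)$ for every $Z\subseteq B$.
\end{lemma}
\begin{proof}
The first inequality is $f(Y)\ge f(L)$. The second follows because removing $Z$
from $N(L)\sm N(Y)$ does not enlarge it.
\end{proof}

\subsection{Computational Models}

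In the streaming model every edge appears once per pass, in arbitrary order.
Space is counted in bits. In the two-party model the edges are partitioned
between two players. ``With high probability'' (w.h.p.) means with probability
$1-n^{-c}$, for a constant $c$ as large as we like. Every subroutine uses fresh
randomness, and we condition on the success of those that succeed w.h.p.

\subsection{Problem Definitions}\label{sec:problems}

\paragraph{Surplus.} Given a bipartite graph, find a nonempty $X\subseteq A$
with $f(X)=\lambda$.

\paragraph{Capacitated bipartite matching (\CBM).} Each vertex $v$ has a
positive integer capacity $c_v\le\poly(n)$. Find nonnegative integer edge values
of maximum sum, with sum at most $c_v$ at each $v$ and with $\tO(n)$ nonzero
values. Also find a vertex cover of minimum total capacity.

With unit capacities, only the left side needs to be small.

\begin{lemma}[{\cite[Appendix B]{AJJST22}}]\label{lem:right}
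Maximum matching with $n'$ left vertices and $\poly(n)$ right vertices reduces,
in $O(\log n)$ passes and $\tO(n')$ space, to an instance with $O(n'\log n)$
vertices.
\end{lemma}
\begin{proof}
Start with $B'=\emptyset$. In each pass, find a maximal matching $M$ that avoids
$B'$ and add its right endpoints to $B'$. Suppose the best matching into $B'$
was $g$ short of optimal. Then it has $g$ disjoint augmenting paths, and each
ends with an edge $vz$ where $z\notin B'$. Either half of these $z$ are covered
by $M$, or half of these $v$ are. In the second case, replace $vz$ by the edge
of $M$ at $v$. Either way the shortfall halves.
\end{proof}

\subsection{Sketching}

We use two linear sketches of vectors in $\{-1,0,1\}^B$. One has $\tO(r)$ bits
and w.h.p.\ recovers the vector if it has at most $r$ nonzero entries, and
reports failure otherwise \cite{CF14}. The other has $\tO(1)$ bits and w.h.p.\
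estimates the number of nonzero entries within a factor $1\pm0.1$ \cite{AMS99}.
By linearity, both apply to the symmetric difference of two sets. The size of
that difference is the \emph{distance} between the sets.

\begin{lemma}[Clustering, cf.\ \cite{BJMY25}]\label{lem:cluster}
Given $\rho>0$ and sketches of at most $n$ sets, we can partition the sets into
classes of diameter $O(\rho h)$ in $\tO(n)$ space. Any fixed family with
pairwise distances at most $\rho$ lies in one class with probability at least
$1/2$.
\end{lemma}
\begin{proof}
Join two sets if their estimated distance is at most $1.1\rho$. The family is a
clique in this graph. Every graph on at most $n$ nodes has a random partition
into classes of weak diameter $O(\log n)$ that leaves each fixed ball of radius
$1$ intact with probability at least $1/2$ \cite{Bar96}. It is found by growing
balls, and adjacency can be tested from the sketches.
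\end{proof}

\section{Cells and Trimming}\label{sec:cells}

Fix a power of two $\ell$ with $\ell/2<|L|\le\ell$, and a number
$k\ge\max(\lambda,1)$. Let $\Delta_0$ be the least power of two that is at least
$h^2\ell$.

\begin{definition}
A \emph{cell} is a pair $(U,Z)$ with $U\subseteq A$ and $Z\subseteq B$. It is
\emph{$\Delta$-good} if
\[
L\subseteq U,\qquad f_Z(L)\le\Delta,\qquad |Z|\le\lambda+\Delta .
\]
A \emph{region} is a pair $(x,R)$ with $x\in R\subseteq A$. It is \emph{good}
if $x\in L\subseteq R$.
\end{definition}

The set $Z$ may be too large to store for every cell. We describe it by one
vertex $u\in A$ and the list $Z\triangle N(u)$. Cells are called disjoint if
their sets $U$ are. In a $\Delta$-good cell with $\Delta\ge0$,
\begin{equation}\label{eq:good}
f_Z(X)\ge-\Delta\ \text{ for all }X\subseteq A,\qquad
|N(v)\triangle Z|\le2\ell+3\Delta\ \text{ for all }v\in L .
\end{equation}
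The first holds because $f_Z(X)\ge\lambda-|Z|$ for $X\ne\emptyset$. For the
second, add up $|N(L)\sm N(v)|\le\ell$, $|N(L)\sm Z|\le\ell+\Delta$, and
$|Z\sm N(L)|=|Z|-\lambda+f_Z(L)\le2\Delta$.

The next lemma adapts the boundary sparsification of \cite{BJMY25}.

\begin{lemma}[Trimming]\label{lem:trim}
Suppose we are given disjoint cells with descriptions of total size $\tO(n)$. In
$\tO(n)$ space and $\tO(\sqrt k)$ passes, we can delete some cells and left
vertices, and store for each remaining cell a set $B_U$ with
$N(U)\sm Z\subseteq B_U\subseteq B\sm Z$. W.h.p., a cell that was $\Delta$-good
for some $0\le\Delta\le\Delta_0$ remains so.
\end{lemma}
\begin{proof}
Put $D=2\ell+3\Delta_0=\tO(\ell)$. Delete every $v\in U$ for which the estimated
distance between $N(v)$ and $Z$ exceeds $1.1D$. Then delete the cells with
$|U|\le\ell/2$ or $|Z|>k+\Delta_0$. By \eqref{eq:good}, a good cell stays good.
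At most $2n/\ell$ cells remain.

A \emph{scan} streams, for every cell, the edges between $U$ and $B\sm Z$. A
scan takes $\tO(\sqrt k)$ passes. If $\ell\le\sqrt k$, recover
$N(v)\triangle Z$, which has at most $2D$ elements, for $n/\ell$ vertices $v$
per pass. If $\ell>\sqrt k$, the sets $Z$ have total size $\tO(n\sqrt k)$. Split
the cells into $\tO(\sqrt k)$ batches whose sets $Z$ fit in memory, and use two
passes per batch.

Sample the left vertices at rate $\min(1,h^2/\ell)$. Initialize $B_U$ as the
union of $N(x)\sm Z$ over the sampled $x\in U$. Then repeat $h+1$ times: in one
scan find a maximal matching between $U$ and $B\sm(Z\cup B_U)$, and add its
right endpoints to $B_U$. In a last scan, delete the vertices of $U$ that have a
neighbor outside $Z\cup B_U$. The total size of the sets $B_U$ is $\tO(n)$.

It remains to show that $P=N(L)\sm(Z\cup B_U)$ becomes empty in a good cell.
W.h.p.\ some $x\in L$ is sampled. For $P'\subseteq P$, the set $Y$ of vertices
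in $L$ with no neighbor in $P'$ contains $x$. So $|P'|\le|L\sm Y|$ by
Lemma~\ref{lem:extreme}, and Hall's theorem matches $P$ into $L$. Each of these
$|P|$ edges meets an edge of the maximal matching, and that edge has its right
endpoint in $P$. Hence each scan removes at least half of $P$.
\end{proof}

For trimmed cells, one ordinary pass streams the edges between $U$ and $B\sm Z$
for all cells at once.

\section{Merging Along Fans}\label{sec:fans}

Fix a trimmed cell $(U,Z)$, a set $Z_0$ with
$Z\subseteq Z_0\subseteq Z\cup B_U$, and a real $\theta>0$. We are also given a
partial map $\nx$ that sends vertices of $B_U\sm Z_0$ to vertices of $U$ or to
\emph{labels}. Each vertex of $U$ has at most one preimage. In the analysis,
$L\subseteq U$ and there may be a distinguished label $a^*$. A vertex
$z\in N(L)\sm Z_0$ is a \emph{leak} unless $\nx(z)\in L$ or $\nx(z)=a^*$.

Let $C\subseteq U$ have a root $u\in C$. A \emph{path} of $C$ is a sequence of
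distinct right vertices $z_1,\dots,z_r$ such that $z_1\in N(u)$, and
$\nx(z_i)\in C$ and $z_{i+1}\in N(\nx(z_i))$ for $i<r$. It is \emph{direct} if
$r=1$. A \emph{fan} is a set of disjoint paths. A fan has at most $|C|$ paths
that are not direct. An \emph{exit} of $C$ is a vertex $z\in B_U\sm Z_0$ for
which $\nx(z)$ is undefined or not in $C$. An \emph{exit fan} has all its
endpoints at exits, and a \emph{$Z_0$-fan} has all its endpoints in $Z_0$.

Fans are found by matching. Take $2|C|$ left copies of $u$. For each $z$ with
$\nx(z)\in C$, take a left vertex $z^*$ adjacent to $z$ and to $N(\nx(z))$. Keep
only these vertices $z$ and the permitted endpoints on the right. Disjoint
augmenting paths for the matching $\{z^*z\}$ are exactly fans. So a maximum
matching gives a maximum fan, if that fan has at most $2|C|$ paths. By
Lemma~\ref{lem:right}, one \CBM{} call handles any family of disjoint sets $C$.

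\paragraph{Algorithm \textsc{Merge}$(Z_0,\nx,\theta)$.}
We maintain a partition of $U$ into \emph{parts}. Initially each vertex is the
root of an active singleton part. There is also an empty inactive part for each
label, and one called \emph{trash}. Repeat the following while an active part
exists.
\begin{enumerate}
\item For each active part $C$, look for an exit fan with at least $\theta$
paths. If there are at least $\theta$ direct paths to exits, take all of them.
Otherwise, if $|C|\ge\theta$, compute a maximum exit fan. If no fan with at
least $\theta$ paths is found, $C$ becomes inactive and is called \emph{stuck}.
\item Give every right vertex a fresh uniform priority in $[0,1]$. Each active
part takes the endpoint $z$ of least priority in its fan. It points to the part
containing the vertex $\nx(z)$, or to the part of the label $\nx(z)$, or to the
trash if $\nx(z)$ is undefined.
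\item Merge each weak component of the pointer graph. If it contains an inactive
part, it inherits the status and root of that part. Otherwise it stays active
and takes the root of a part on its cycle.
\end{enumerate}
The number of active parts at least halves in each round. Direct paths are
counted and not stored. So the algorithm uses $\tO(n)$ space, $\tO(1)$ passes
and $O(h)$ calls to \CBM.

A stuck part has no exit fan with $2\theta$ or more paths. This remains true
when other parts join it, since paths can be cut at their first exit from the
original part.

\begin{lemma}\label{lem:merge}
Suppose there are at most $\theta/h^3$ leaks. With probability $1-o(1)$, every
final part that meets $L$ is the part of $a^*$, or is stuck and has its root in
$L$.
\end{lemma}
\begin{proof}
We maintain the invariant that a part meeting $L$ is the part of $a^*$ or has
its root in $L$. Consider the fans of the active parts with roots in $L$. If a
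path in one of them contains no leak, then by induction along the path its
endpoint $z$ has $\nx(z)\in L$ or $\nx(z)=a^*$. If all these parts choose such
paths, Step 3 preserves the invariant.

Call a right vertex \emph{bad} if it is the endpoint of a path, in one of these
fans, that contains a leak. A leak $z$ is an interior vertex of at most one
path, because that path must belong to the part containing $\nx(z)$. So there
are at most $2\theta/h^3$ bad vertices, and they are determined before the
priorities are drawn. With probability $1-n^{-4}$, every chosen endpoint has
priority at most $5\ln n/\theta$. A bad vertex has such a priority with total
probability $O(h^{-2})$. There are at most $h+1$ rounds.
\end{proof}

\begin{lemma}\label{lem:stuck}
Suppose there are at most $\theta$ leaks, and $C$ is a stuck part with root
$u\in L$.
\begin{enumerate}[(i)]
\item Some nonempty $Y\subseteq L\cap C$ has $f_{Z_0}(Y)<3\theta$. In
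particular, $f_{Z_0}(L)<3\theta$.
\item A maximum $Z_0$-fan of $C$ has at least $\lambda-3\theta$ paths, and at
most $\theta$ of its endpoints lie outside $N(L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Menger's theorem, fewer than $2\theta$ right vertices meet all paths to
exits. Add the leaks to get a set $Q$ with $|Q|<3\theta$. Let $Y$ consist of $u$
and all $\nx(z)$, where $z$ is the endpoint of a path avoiding $Q\cup Z_0$. Such
a $z$ is neither an exit nor a leak, so $Y\subseteq L\cap C$ by induction. The
map $\nx$ sends $N(Y)\sm(Q\cup Z_0)$ injectively into $Y$. Hence
$f_{Z_0}(Y)\le|Q|$. With Lemma~\ref{lem:extreme} this proves (i).

For (ii), let $Q'$ be a smallest set meeting all paths to $Z_0$. Define $Y$ in
the same way from the paths avoiding $Q\cup Q'$. Now $\nx$ sends
$N(Y)\sm(Q\cup Q')$ injectively into $Y$, so
$\lambda\le f(Y)\le3\theta+|Q'|$. Menger's theorem gives the bound on the fan.
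Finally, a path that ends outside $N(L)$ contains a leak.
\end{proof}

Some maximum $Z_0$-fan contains all the direct paths to $Z_0$. The
\emph{signature} of a stuck part $C$ is the endpoint set of such a fan if
$|C|\ge\theta$, and is $N(u)\cap Z_0$ otherwise. Under the hypotheses of
Lemma~\ref{lem:stuck}, the signature $\Sigma\subseteq Z_0$ satisfies
\begin{equation}\label{eq:sig}
|\Sigma\sm N(L)|\le\theta,\qquad |\Sigma\cap N(L)|\ge\lambda-4\theta .
\end{equation}

\section{A Schematic Reduction for Surplus}\label{sec:red}

\subsection{Closures}

Fix a trimmed cell $(U,Z)$ and write $N'(X)=N(X)\sm Z$. For a \emph{supply}
vector $s\ge0$ on $U$, a set $X\subseteq U$ and a vertex $x\in U$, define
\[
F_s(X)=|N'(X)|-s(X),\qquad \phi(s)=\min_X F_s(X),\qquad
\psi_x(s)=\min_{X\ni x}F_s(X)-\phi(s).
\]
Here $X$ may be empty. The submodular function $F_s$ has a unique minimal
minimizer, the \emph{closure} $X(s)$.

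An \emph{$s$-flow} is a nonnegative weighting of the edges between $U$ and
$B\sm Z$ with load at most $s_v$ at each $v\in U$ and at most $1$ at each right
vertex. We denote a flow and its vector of left loads by the same letter. By the
max-flow min-cut theorem, a maximum $s$-flow has value $s(U)+\phi(s)$. It gives
load $s_v$ to every $v\notin X(s)$, and it fills $N'(X(s))$ entirely from
$X(s)$.

All our supplies have a common denominator and numerators bounded by
$\poly(n)$, so a maximum $s$-flow is one \CBM{} call. So is $X(s)$: omit the
vertices of supply zero, lower the other supplies by a small enough
$1/\poly(n)$, and take the left vertices outside a minimum cover.

\begin{lemma}\label{lem:mono}
If $s'\le s$ outside $X(s)$, then $X(s')\subseteq X(s)$. If $s'\le s$
everywhere, then also $\psi_x(s)\le\psi_x(s')$.
\end{lemma}
\begin{proof}
Put $W=X(s)$. For every $X$, submodularity and $s'(X\sm W)\le s(X\sm W)$ give
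\[
F_{s'}(X)-F_{s'}(X\cap W)\ \ge\ F_s(X\cup W)-F_s(W)\ \ge\ 0 .
\]
Taking $X=X(s')$ proves the first claim. Taking a minimizer of $F_{s'}$ among
the sets containing $x$ proves the second.
\end{proof}

\subsection{The Reduction}

Let $K=4^{\lceil h^{2/3}\rceil}$. Each cell carries a scale $\Delta$, a set
$H\subseteq U$, and base supplies $\sigma\in[0,1]^U$. A new cell is trimmed and
starts with $H=U$ and $\sigma=\mathbf 1$. Put
\[
\delta=\Delta/K,\qquad\theta_1=h^5\delta,\qquad\theta_2=h^9\delta .
\]
For a multiset $T$ of \emph{terminals}, let $s^T$ be $\sigma$ plus $4\Delta$ for
each occurrence of a terminal. We write $X(T)$, $\phi(T)$ and $\psi_x(T)$ for
the values at $s^T$.

To \emph{round} a flow, we assign each right vertex to at most one left
neighbor. Each $z$ goes to $v$ with probability equal to the flow on $vz$, and
each non-terminal receives at most one vertex. This is dependent rounding
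\cite{GKPS06} on the stored support of the flow. Given $Z_0$, we then set
$\nx(z)=v$ whenever $z\notin Z_0$ is assigned to a non-terminal $v$.

\paragraph{One step of a cell.}
If $\Delta<1$, find a maximum matching from $U$ to $B\sm Z$, and let $\nx(z)$ be
the partner of $z$. Run \textsc{Merge}$(Z,\nx,1/3)$. Replace the cell by the
regions $(u,C)$, where $C$ is a stuck part and $u$ is its root.

If $\Delta\ge1$, guess a power of two $r\le2n$ uniformly at random. The guess is
\emph{correct} if $r/2<|L\cap H|\le r$. For $v\in H$, replace $\sigma_v$ by
$\max(0,\sigma_v-\delta/r)$. Let
\[
q=\lfloor|H|/(240K^3r)\rfloor .
\]
If $q=0$, replace the cell by the region $(x,U)$ for a uniform $x\in H$, or
drop it if $H$ is empty. Otherwise draw a sequence $T$ of $40Kq$ independent
uniform vertices of $H$, and perform one of the following three operations,
chosen uniformly.
\begin{description}
\item[Shrink.] Replace $H$ by $X(T)$.
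\item[Split.] Put $Z_0=Z\cup N(X(T))$. Round a maximum $s^T$-flow and run
\textsc{Merge}$(Z_0,\nx,\theta_2)$. Cluster the signatures of the stuck parts by
Lemma~\ref{lem:cluster} with $\rho=12\theta_2$. Replace the cell by one new cell
$(U',Z')$ of scale $\Delta/\sqrt K$ per class. Here $U'$ is the union of the
parts in the class, and $Z'$ is one of their signatures.
\item[Label.] Cut $T$ into $40K$ blocks of length $q$, and choose
$i\in\{0,\dots,40K-1\}$ uniformly. Let $T_1$ consist of the first $i$ blocks.
Let $t_1,\dots,t_q$ be the next block, and let $T_2$ be $T_1$ together with this
block. Put $Z_0=Z\cup N(X(T_1))$.

Compute a maximum $s^{T_1}$-flow $b^1$ and a maximum $s^{T_2}$-flow. Within the
union of their supports, augment $b^1$ to a maximum $s^{T_2}$-flow $b$. Left
loads do not decrease under augmentation. Round $b$ to obtain $\nx$.

Write each $a\in[q]$ with $h$ bits. For each position $j$ and each
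$\beta\in\{0,1\}$, compute $X_{j,\beta}=X(T_1+\{t_a:a_j=\beta\})$. For
$z\notin Z_0$, reset $\nx(z)$ to the label $a$ if, for all $j$, we have
$z\in N(X_{j,a_j})\sm N(X_{j,1-a_j})$.

Run \textsc{Merge}$(Z_0,\nx,\theta_1)$, and let $R_a$ be the part of label $a$.
Replace the cell by the regions $(t_a,R_a)$ for which $t_a\in R_a$.
\end{description}

\paragraph{One run.}
\begin{enumerate}
\item Guess $\ell$. Cluster the sets $N(v)$, $v\in A$, with $\rho=2\ell$. For
each class $U$, pick $u\in U$ and create the cell $(U,N(u))$ of scale
$\Delta_0$.
\item For $\tau=\Theta((\log n/\log K)^2)$ rounds, let every cell take one step.
\item For each region $(x,R)$, trim the cell $(R,N(x))$. If it still contains
$x$, compute the closure $X$ of the supply that is $0$ at $x$ and $1$ elsewhere.
Return the set $X\cup\{x\}$ of smallest value $f$ over all regions.
\end{enumerate}

\subsection{Correctness}

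Call a cell \emph{valid} if it is $\Delta$-good for its scale $\Delta$, and the
following hold, where $j$ is the number of times it has been shrunk:
\begin{enumerate}[(V1)]
\item $L\cap H\ne\emptyset$ and $|H|\le n/K^j$;
\item $|L|-\sigma(L)\le j\delta$;
\item $X(s)\subseteq H$ for every supply $s$ that is at most $\sigma$ outside
$H$.
\end{enumerate}
A new $\Delta$-good cell is valid.

\begin{lemma}\label{lem:step}
Suppose a valid cell takes a step, with a correct guess of $r$ if
$\Delta\ge1$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item With probability $\Omega(1)$, the step is a Shrink or a Split that yields
a valid cell.
\item With probability $\Omega(K^{-3})$, the step yields a good region.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{The case $\Delta<1$.}
By integrality, $|Z|\le\lambda$, $f_Z\ge0$ and $f_Z(L)=0$. So the matching
covers $U$ and matches $N'(L)$ onto $L$. There are no leaks and no labels. By
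Lemma~\ref{lem:merge}, with probability $1-o(1)$ some stuck part $C$ has its
root in $L$. Lemma~\ref{lem:stuck}(i) gives a nonempty $Y\subseteq L\cap C$ with
$f_Z(Y)\le0$. Then $f(Y)\le|Z|\le\lambda$, so $Y=L$ by the minimality of $L$.
Thus $C$ gives a good region.

\medskip\noindent\textbf{Preparation for $\Delta\ge1$.}
If $q=0$, then $|L\cap H|/|H|\ge1/(480K^3)$ and (b) holds. Assume $q\ge1$. After
$\sigma$ is lowered,
\begin{equation}\label{eq:loss}
|L|-\sigma(L)\le(j+1)\delta\le h\delta\le\Delta .
\end{equation}
So $F_\sigma(L)\le2\Delta$. Also $\phi(\sigma)\ge-\Delta$ by \eqref{eq:good}.
Lemma~\ref{lem:mono} now gives, for every multiset $T'$ and every $x\in L$,
\begin{equation}\label{eq:psi}
0\le\psi_x(T')\le3\Delta .
\end{equation}
Making $x$ a terminal adds $4\Delta$ to its supply. Hence $X(T'+x)$ contains
$x$, it minimizes $F_{s^{T'}}$ among the sets containing $x$, and
\begin{equation}\label{eq:phi}
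\phi(T'+x)=\phi(T')+\psi_x(T')-4\Delta .
\end{equation}
In particular, if $X(T')$ misses $L$, then $T'$ has no terminal in $L$.

Put $\chi(T')=f_{Z\cup N(X(T'))}(L)$. It is at most $\Delta$, and it does not
increase when terminals are added. The sample $T$ satisfies exactly one of
\begin{align*}
\mathcal E_1&:\ X(T)\cap L\ne\emptyset,\\
\mathcal E_2&:\ X(T)\cap L=\emptyset\text{ and }\chi(T)<3\theta_1,\\
\mathcal E_3&:\ X(T)\cap L=\emptyset\text{ and }\chi(T)\ge3\theta_1 .
\end{align*}

\medskip\noindent\textbf{Case 1: $\Pr[\mathcal E_1]\ge0.1$.}
Suppose $\mathcal E_1$ holds and Shrink is chosen. By (V3), $X=X(T)$ lies in
$H$. From $F_{s^T}(X)\le0$ and \eqref{eq:good},
\[
|X|-\sigma(X)\le4\Delta|T|+\Delta\le5\Delta|T| .
\]
A non-terminal $v\in X$ has $\sigma_v>0$, by the minimality of $X$, and hence
$1-\sigma_v\ge\delta/r$. So $|X|\le|T|+5Kr|T|\le6Kr|T|\le|H|/K$. This gives
(V1). Inequality \eqref{eq:loss} gives (V2), and Lemma~\ref{lem:mono} gives
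(V3). So (a) holds.

\medskip\noindent\textbf{Case 2: $\Pr[\mathcal E_2]\ge0.1$.}
Suppose $\mathcal E_2$ holds and Split is chosen. The set $L$ has no terminals.
It sends $\sigma(L)$ units of flow, all into $N(L)\sm Z_0$. The expected number
of leaks is therefore
\[
|N(L)\sm Z_0|-\sigma(L)=\chi(T)+|L|-\sigma(L)\le4\theta_1 .
\]
This number is nonnegative, so
\begin{equation}\label{eq:z0}
f_{Z_0}(L)\ge-h\delta,\qquad\text{that is,}\qquad
|N(L)\cap Z_0|\le\lambda+h\delta .
\end{equation}
With probability at least $1/2$ there are at most $8\theta_1\le\theta_2/h^3$
leaks. By Lemma~\ref{lem:merge}, with probability $1-o(1)$ the set $L$ is then
covered by stuck parts with roots in $L$. By \eqref{eq:sig} and \eqref{eq:z0},
each of their signatures is within distance $6\theta_2$ of $N(L)\cap Z_0$. With
probability at least $1/2$ they lie in one class.

The resulting cell $(U',Z')$ has $L\subseteq U'$, and $Z'$ is within distance
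$O(h\theta_2)=O(h^{10}\delta)$ of $N(L)\cap Z_0$. Therefore
$|Z'|\le\lambda+O(h^{10}\delta)$ and
$f_{Z'}(L)\le\chi(T)+O(h^{10}\delta)$. Since $h^{10}=o(\sqrt K)$, the cell is
$(\Delta/\sqrt K)$-good. So (a) holds.

\medskip\noindent\textbf{Case 3: $\Pr[\mathcal E_3]\ge0.8$.}
Suppose Label is chosen. For $x\in L$, put
$g_x(T')=\psi_x(T')+\max(0,\chi(T'))$. This lies in $[0,4\Delta]$ and does not
increase when terminals are added. Since $i$ is uniform,
$\mathbb E[g_x(T_1)-g_x(T_2)]\le\delta/10$. The conditions in $\mathcal E_3$
pass to sub-multisets. So for each fixed $x\in L$ and $a\in[q]$, with
probability at least $0.7$ the multiset $T^-=T_2-t_a$ satisfies
\begin{equation}\label{eq:stable}
X(T^-)\cap L=\emptyset,\qquad\chi(T^-)\ge3\theta_1,\qquad
g_x(T_1)-g_x(T^-)\le\delta .
\end{equation}
The vertex $t_a$ is independent of $(T_1,T^-)$. Hence, with probability at least
$0.7|L\cap H|/|H|$, we have $t_a\in L$ and \eqref{eq:stable} holds for $x=t_a$.
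These events are disjoint for different $a$, because \eqref{eq:stable} implies
that $T^-$ has no terminal in $L$. So one of them occurs with probability
$\Omega(q|L\cap H|/|H|)=\Omega(K^{-3})$. Condition on this, call the index
$a^*$, and put $x=t_{a^*}$ and $Y=X(T_1+x)$.

We first show that $L\cup Y$ nearly fills its neighborhood in the flow $b$. As
$x\notin X(T_1)$, we have $b_x\ge b^1_x=\sigma_x$. Removing $b_x-\sigma_x$ units
of flow at $x$ turns $b$ into an $s^{T^-}$-flow. By \eqref{eq:phi}, the maximum
flow values for $T_2$ and $T^-$ differ by $\psi_x(T^-)$. So
\[
b_x-b^1_x\ge\psi_x(T^-)\ge\psi_x(T_1)-\delta .
\]
Since $Y\supseteq X(T_1)$, we have $b^1(Y)=s^{T_1}(Y)+\phi(T_1)$. Since $Y$
minimizes $F_{s^{T_1}}$ among the sets containing $x$, we have
$|N'(Y)|=s^{T_1}(Y)+\phi(T_1)+\psi_x(T_1)$. Hence $b(Y)\ge|N'(Y)|-\delta$.
Lemma~\ref{lem:extreme} applied to $L\cap Y$ gives
$|N(L)\sm N(Y)|\le|L\sm Y|$. Also
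$b(L\sm Y)\ge\sigma(L\sm Y)\ge|L\sm Y|-h\delta$. Together,
\begin{equation}\label{eq:slack}
|N'(L\cup Y)|-b(L\cup Y)\le(h+1)\delta .
\end{equation}

Now we count the leaks. By \eqref{eq:stable}, at most
$\chi(T_1)-\chi(T^-)\le\delta$ vertices of $N(L)\sm Z_0$ lie in $N(X(T^-))$.
Consider any other $z\in N(L)\sm Z_0$. For all positions $j$,
Lemma~\ref{lem:mono} gives
\[
X_{j,1-a^*_j}\subseteq X(T^-)\qquad\text{and}\qquad Y\subseteq X_{j,a^*_j}.
\]
So $z$ can receive no label other than $a^*$, and it does receive $a^*$ if
$z\in N(Y)$. If $z\notin N(Y)$, it is a leak only when the rounding does not
assign it to $L\cup Y$. Here we use that the only terminal in $L$ is $x\in Y$.
By \eqref{eq:slack}, the expected number of leaks is at most $(h+2)\delta$.

With probability at least $1/2$, then, there are at most $\theta_1/h^3$ leaks.
Since $f_{Z_0}(L)=\chi(T_1)\ge3\theta_1$, Lemma~\ref{lem:stuck}(i) shows that no
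stuck part has its root in $L$. Lemma~\ref{lem:merge} gives
$L\subseteq R_{a^*}$ with probability $1-o(1)$. So (b) holds.
\end{proof}

\begin{lemma}\label{lem:run}
If $\lambda\le k$, one run returns a minimizer of $f$ with probability at least
$2^{-O(\log^{2/3}n\,\log\log n)}$.
\end{lemma}
\begin{proof}
The guess of $\ell$ is right with probability $\Omega(1/h)$. By
Lemma~\ref{lem:extreme}, each $N(v)$ with $v\in L$ is within distance $\ell$ of
$N(L)$. So with probability at least $1/2$, some initial cell has
$L\subseteq U$ and $|Z\triangle N(L)|=O(h\ell)$. That cell is $\Delta_0$-good.

By (V1), a valid cell is shrunk at most $\log n/\log K$ times. The scale drops
below $1$ after $O(\log n/\log K)$ Splits. So a sequence of valid cells has
fewer than $\tau=O(\log^{2/3}n)$ members, if the constant in $\tau$ is large
enough. Each guess of $r$ is correct with probability $\Omega(1/h)$. By
Lemma~\ref{lem:step} and induction, a good region appears with probability at
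least $h^{-O(\tau)}K^{-3}$.

If $(x,R)$ is good, then the cell $(R,N(x))$ is $\ell$-good, so trimming keeps
$L$. Step 3 minimizes $f$ over the remaining sets that contain $x$, and so it
finds a set of value $\lambda$.
\end{proof}

\subsection{Implementation in the Streaming Model}

\begin{lemma}\label{lem:impl}
One run takes $\tO(n)$ space, $\tO(K+\sqrt k)$ passes, and $\tO(K)$ calls to
\CBM{} on $\tO(n)$ vertices.
\end{lemma}
\begin{proof}
The cells and regions are disjoint, and we process them together. New cells are
trimmed once per round, by Lemma~\ref{lem:trim}. Flows and closures are computed
on the disjoint union of the graphs between $U$ and $B_U$, which has $\tO(n)$
vertices. Each step needs $O(h)$ of them. The sets $Z_0\sm Z$ and
$N'(X_{j,\beta})$ lie in $B_U$ and are stored. We bounded the cost of
\textsc{Merge} in Section~\ref{sec:fans}. In Step 3, the value of a set is read
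off from $|N(x)|$ and its neighbors in $B_R$.

It remains to compute signatures. For a stuck part with $|C|\ge\theta_2$ and
root $u$, we need a maximum fan to $Z_0\sm N(u)$. So we must be able to test
whether an arriving right vertex is in $N(u)$. We try to recover
$N(u)\triangle Z$ with sparsity $2|C|+9\Delta$, and drop the part if this fails.
Since $|C|\ge\Delta/K$, these sketches have total size $\tO(Kn)$. We handle the
parts in $O(K)$ batches.

Recovery succeeds for the parts used in Case 2 of Lemma~\ref{lem:step}. For such
a part, $|N(u)\sm Z_0|\le|C|+2\theta_2$ because it is stuck. By \eqref{eq:z0},
\[
|N(u)\cap(Z_0\sm Z)|\le f_Z(L)-f_{Z_0}(L)\le2\Delta .
\]
So $|N(u)\sm Z|\le|C|+4\Delta$. Since $|Z|\le\lambda+\Delta\le|N(u)|+\Delta$, we
also have $|Z\sm N(u)|\le|C|+5\Delta$.

For each part we keep only the endpoints of its non-direct paths, of which there
are at most $|C|$. The rest of its signature is $N(u)\sm(B_U\sm Z_0)$, so one
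more pass sketches all the signatures. A signature differs from $N(u)$ in at
most $2|C|+2\theta_2=2|C|+\tO(\ell)$ elements. We build this list only for
classes with more than $\ell/2$ left vertices, since trimming deletes the
others. The new cells thus have descriptions of total size $\tO(n)$.
\end{proof}

\section{Reductions Between Problems and Proofs of Main Theorems}
\label{sec:main}

The following is a directed form of the global-to-single-sink reduction of
\cite{BJMY25}.

\begin{lemma}\label{lem:global}
In $\tO(n)$ space and $O(1)$ passes, directed vertex connectivity reduces to two
surplus instances on $\tO(n)$ vertices. W.h.p.\ the smaller of their optimal
values is $\kappa$. Every nonempty set $X$ in either instance yields a vertex
cut of size at most $f(X)$.
\end{lemma}
\begin{proof}
Let $d$ be the smallest in-degree or out-degree. If $d=n-1$, the graph is
complete. Otherwise $\kappa\le d$. We build one instance for $G$ and one for its
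reverse. In one of the two, some minimum cut $(L,S,R)$ has $|R|\ge(n-d)/2$.

Sample $O(n\log n/(n-d))$ sinks. W.h.p.\ one of them is in $R$. For a sink $t$,
let $A_t$ be the set of vertices other than $t$ that have no arc to $t$. Then
$|A_t|\le n-d$, so sparse recovery finds all these sets in one pass and
$\tO(n)$ space.

The left vertices are the pairs $(t,v)$ with $v\in A_t$. The right side has a
private vertex $(t,u)$ for each $u\in A_t$, and a shared copy of each vertex of
$G$. For each $u$ in the closed out-neighborhood of $v$, join $(t,v)$ to the
private vertex $(t,u)$ if $u\in A_t$, and to the shared copy of $u$ otherwise.
These edges can be generated during a pass over $G$.

If $X_t\neq\emptyset$ uses only the sink $t$, then $f(X_t)$ is the number of
out-neighbors of the corresponding vertex set. These out-neighbors separate the
set from $t$. For $t\in R$, the copy of $L$ has value $\kappa$. A general $X$
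splits into such sets $X_t$, and $f(X)\ge f(X_t)$ for each nonempty one, because
every other member of $X$ has its own private neighbor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
For $k=1,2,4,\dots$, perform $2^{O(\log^{2/3}n\,\log\log n)}$ runs, one after
another, on both instances of Lemma~\ref{lem:global}. Keep the best set found.
Stop after the first $k$ for which its value is at most $k$. Every value found
is at least $\kappa$, so we do not stop while $k<\kappa$. At the first
$k\ge\kappa$ we find a set of value $\kappa$ w.h.p., by Lemma~\ref{lem:run}.
Lemma~\ref{lem:impl} gives the costs, and one more pass outputs the cut.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Answer the calls in Theorem~\ref{thm:red} using Lemma~\ref{lem:cbm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
The players simulate each pass of Theorem~\ref{thm:red} with $\tO(n)$ bits. Each
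edge of a \CBM{} instance is known to one of them. A maximum capacitated
matching can be found with $\tO(n)$ bits \cite{BBEMN22}. A search along
alternating paths then gives a minimum cover with $\tO(n)$ more bits.
\end{proof}

\appendix
\section{Bipartite Matching in the Streaming Model}\label{app}

We prove Lemma~\ref{lem:cbm}. The idea of reweighting constraints by leverage to
get $\tO(\sqrt d)$ iterations in dimension $d$ is due to Lee and Sidford
\cite{LS14}; see also \cite{BLSS20}. Sampled steps appear in \cite{CLS19}. Here
each step adds only $\tO(\sqrt d)$ constraints to the support of the primal
solution, so the whole state can be stored. Notation in this appendix is local.

\subsection{The State}

Let the graph have $d\le n$ vertices. The fractional cover problem is to
minimize $c^\top y$ subject to $m$ rows $s_e:=a_e^\top y-b_e\ge0$. The rows are
$y_u+y_v\ge1$ for each edge and $y_v\ge0$ for each vertex. We maintain $y$ with
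$s>0$, and $x\ge0$ with $\sum_ex_ea_e=c$. On the edge rows, $x$ is a fractional
capacitated matching. The duality gap is $W=\sum_ex_es_e$. With
$p=\lceil100\ln(m+n)\rceil$, put
\[
Q=\sum_e\frac{x_e}{s_e}a_ea_e^\top,\qquad
\rho_e=\frac{a_e^\top Q^{-1}a_e}{s_e^2},\qquad
\Psi=\|\rho\|_p,\qquad N=W\Psi .
\]
Initially $x$ is $c_v$ on the row of each vertex $v$ and zero on the edge rows,
and $y_v=2\|c\|_\infty/c_v\ge2$. Then $W=2d\|c\|_\infty$ and
$\rho_e\le1/(2\|c\|_\infty)$ for all $e$. So $N\le2d$.

Normalize by $v_e=(\Psi Q)^{-1/2}a_e/s_e$ and $w_e=\Psi x_es_e$. Then
\[
\sum_ew_ev_ev_e^\top=I,\qquad|v_e|\le1,\qquad\sum_ew_e=N\ge d,
\]
and $\pi_e=|v_e|^{2p}$ is a probability distribution. Define
\begin{gather*}
M=\sum_e|v_e|^{2p-2}v_ev_e^\top,\qquad\mu_e=v_e^\top Mv_e,\\
g=\sum_e\pi_ev_e,\qquad\bar v=\sum_ew_ev_e,\qquad u=\sum_ew_e\mu_ev_e .
\end{gather*}
Let $\alpha=|g|\le1$, $\beta=\|M\|_F$ and $t=\alpha+\beta$. Since $\tr M=1$, we
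have $d^{-1/2}\le\beta\le1$. We will use
\begin{equation}\label{eq:facts}
\begin{gathered}
\sum_e\pi_ev_ev_e^\top\preceq M,\qquad\mu_e\le\beta,\qquad
\sum_ew_e\mu_e=1,\qquad\sum_ew_e\mu_e^2\le\beta^2,\\
|u|\le\beta,\qquad|\bar v|\le\sqrt N,\qquad
0.9\beta^2\le\sum_e\pi_e\mu_e\le\beta^2 .
\end{gathered}
\end{equation}
The fourth follows from $\mu_e^2\le|Mv_e|^2$, and the next two follow by
Cauchy--Schwarz. For the last, note that $\sum_e|v_e|^{2p-2}\mu_e=\beta^2$. The
rows with $|v_e|^2<0.95$ contribute at most $m\cdot0.95^p\le\beta^2/20$ to this
sum.

\subsection{One Step}

Let $c_0$ be a small enough absolute constant. Put $\eta=c_0/p$,
$\theta=c_0\eta/p$ and $\varepsilon=\eta/(100\sqrt N)$. A step has a parameter
$\gamma\ge0$ that is a multiple of $\theta$. Draw $\gamma/\theta$ independent
rows from $\pi$, and let $\xi_e$ be $\theta$ times the number of draws of $e$.
Put
\[
z=\sum_e\xi_ev_e-\gamma g,\qquad\zeta=\gamma g-\varepsilon\bar v,\qquad
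q_e=\ip{v_e}{\zeta},\qquad r_e=-\varepsilon-q_e-\ip{v_e}{z}.
\]
The new state is
\[
y'=y+(\Psi Q)^{-1/2}\zeta,\qquad x'_e=\frac{w_e(1+r_e)+\xi_e}{\Psi s_e}.
\]
Thus $s'_e=s_e(1+q_e)$. Since $\sum_e(w_er_e+\xi_e)v_e=0$, we still have
$\sum_ex'_ea_e=c$, and
\begin{equation}\label{eq:gap}
\Psi W'=(1-\varepsilon)N+\gamma-\ip{\bar v}{z}.
\end{equation}
For $\gamma=0$, all $|q_e|$ and $|r_e|$ are at most $\eta$. The new state is
then feasible, with $W'=(1-\varepsilon)W$ and $\Psi'\le2\Psi$.

\begin{lemma}\label{lem:ipm}
Suppose $N\ge400^2d$ and $\eta/2\le\gamma t\le\eta$. With probability at least
$1/2$, we have $x'\ge0$, $s'>0$, $W'\le(1-\varepsilon/2)W$ and $\Psi'\le\Psi$.
\end{lemma}
\begin{proof}
All implicit constants are independent of $c_0$. We have $|\zeta|\le2\eta$. For
any fixed vector $\omega$, the variable $\ip{\omega}{z}$ has mean zero and
variance at most
\begin{equation}\label{eq:var}
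\gamma\theta\,\omega^\top M\omega\le\theta\eta|\omega|^2 .
\end{equation}
We claim that each of the following four events has probability at least $0.9$.
\begin{enumerate}[(1)]
\item \emph{$|\ip{v_e}{z}|\le\eta$ for all $e$, and
$\|\sum_e\xi_ev_ev_e^\top\|\le6\eta$.}
The first part is Bernstein's inequality with \eqref{eq:var}, as
$\eta/\theta=p/c_0$. The second is the matrix Chernoff bound \cite{Tro12}: the
summands are positive semidefinite with norm at most $\theta$, and their
expected sum has norm at most $\gamma\beta\le\eta$.

\item \emph{$W'\le(1-\varepsilon/2)W$.}
We have $\gamma\le\eta\sqrt d\le\varepsilon N/4$. By \eqref{eq:var} and
Chebyshev's inequality, $|\ip{\bar v}{z}|\le\varepsilon N/4$ with the required
probability. Apply \eqref{eq:gap}.

\item \emph{$\sum_ew_e\mu_e(r_e^2+q_e^2)=O(\eta^2t)$ and
$\sum_e\xi_e\mu_e=O(\eta t)$.}
By \eqref{eq:facts} and \eqref{eq:var}, the first sum has expectation
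$O(\varepsilon^2+\beta|\zeta|^2+\gamma\theta\beta^2)=O(\eta^2t)$. The second has
expectation at most $\gamma\beta^2\le\eta t$. Apply Markov's inequality.

\item \emph{$\Lambda:=-\varepsilon+2\ip{g-u}{\zeta}-\ip uz+\sum_e\xi_e\mu_e$ is
at least $\eta t/50$.}
Using $\varepsilon\le\varepsilon\sqrt N\,t$ and \eqref{eq:facts},
\[
\mathbb E\Lambda\ge\gamma(2\alpha^2-2\alpha\beta+0.9\beta^2)
-3\varepsilon\sqrt N\,t\ge\frac{\gamma t^2}{7}-\frac{3\eta t}{100}
\ge\frac{\eta t}{25}.
\]
Each of the two random terms has variance at most
$\gamma\theta\beta^3\le\theta\eta t^2$. Apply Chebyshev's inequality.
\end{enumerate}

Assume all four. By (1), $|q_e|$ and $|r_e|$ are $O(\eta)$, so $x'\ge0$ and
$s'>0$. Since $1/(1+q)\ge1-q$, we have $Q^{-1/2}Q'Q^{-1/2}\succeq I+E$, where
$E=E_1+E_2$ and
\[
E_1=\sum_ew_ek_ev_ev_e^\top,\qquad k_e=r_e-q_e-r_eq_e,\qquad
E_2=\sum_e\xi_e(1-q_e)v_ev_e^\top .
\]
Both matrices have norm $O(\eta)$, and $E_2^2\preceq O(\eta)E_2$. If $V$ has
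rows $\sqrt{w_e}\,v_e^\top$, then $VV^\top\preceq I$. This gives
$E_1^2\preceq\sum_ew_ek_e^2v_ev_e^\top$. Using $E^2\preceq2E_1^2+2E_2^2$ and (3),
\[
\tr(ME^2)=O(\eta^2t),\qquad\tr(ME)+2\ip g\zeta=\Lambda\pm O(\eta^2t).
\]
Also $\sum_e\pi_eq_e^2\le\beta|\zeta|^2=O(\eta^2t)$.

Put $\hat v_e=v_e/|v_e|$. From $(I+E)^{-1}\preceq I-E+2E^2$ we get
\[
\frac{\rho'_e}{\Psi}\le
|v_e|^2\,\frac{1-\hat v_e^\top E\hat v_e+2|E\hat v_e|^2}{(1+q_e)^2}.
\]
Raise this to the power $p$. Since $p\eta=c_0$ is small, a second-order
expansion gives
\[
(\rho'_e/\Psi)^p\le\pi_e\Big(1-p(\hat v_e^\top E\hat v_e+2q_e)
+O(p^2)(|E\hat v_e|^2+q_e^2)\Big).
\]
Summing over $e$ and using (4), we obtain
$(\Psi'/\Psi)^p\le1-p\Lambda+O(p^2\eta^2t)\le1-p\eta t/100$.
\end{proof}

\subsection{Implementation}

\begin{proof}[Proof of Lemma~\ref{lem:cbm}]
We store $y$ and the support of $x$, and hence $Q$. When a row arrives we can
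compute $\rho_e$. So $O(1)$ passes compute $\Psi$ and $\sum_e\pi_ea_e/s_e$, and
draw samples from $\pi$. Given these, a step needs only linear solves with $Q$.

If $N<400^2d$, take the step with $\gamma=0$. Otherwise try each
$\gamma=2^j\theta\le\eta\sqrt d$ for $O(\log n)$ independent trials. Check the
conclusions of Lemma~\ref{lem:ipm} with one pass per trial, and accept the first
success. One of these values satisfies $\eta/2\le\gamma t\le\eta$, so a success
occurs w.h.p.

Throughout, $N=O(d)$, and each step multiplies $W$ by
$1-\Omega(1/(p\sqrt d))$. After $\tO(\sqrt d)$ steps we have $W<1/4$. Each step
adds at most $\eta\sqrt d/\theta=\tO(\sqrt d)$ rows to the support. The support
therefore always has $\tO(d)$ rows.

Words of $O(\log n)$ bits suffice. While $W\ge1/4$, the entries of $x$ and $y$,
and the numbers $\Psi$ and $1/\Psi$, are at most $\poly(n)$. If $e$ has the
smallest slack, then $\|Q\|\le\poly(n)/s_e$, so $\rho_e\le\Psi$ gives
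$s_e\ge1/\poly(n)$. The vertex rows give $(Q^{-1})_{vv}\le\Psi y_v^2$. Hence $Q$
is polynomially conditioned, and its linear systems can be solved iteratively in
$\tO(n)$ space. Computing to accuracy $n^{-C}$, for a large constant $C$,
changes $\log W$, $\log\Psi$ and $\sum_ex_ea_e$ by an arbitrarily small inverse
polynomial over the entire execution.

At the end, $x$ and $y$ are both within $1/2$ of the optimum, which is an
integer. By integrality of the bipartite matching polytope, the support of $x$
contains an optimal integral solution, which we find in memory. For
$\omega\in(0,1]$, the left vertices with $y_v\ge\omega$ and the right vertices
with $y_v>1-\omega$ form a cover. Its average capacity over $\omega$ is at most
$c^\top y$, so the best threshold gives a minimum cover.
\end{proof}

\end{document}
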